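\documentclass[12pt]{article}
\usepackage{amsthm, amssymb, amsmath, fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\def\CC{\mathbb{C}}
\def\EE{\mathbb{E}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\def\cY{\mathcal{Y}}
\def\fp{\mathfrak{p}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rank}{rank}

\title{A construction of number fields with squarefree discriminant and bounded root discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove unconditionally that there is an absolute constant $C$ such that for every $n \geq 2$, some number field of degree $n$ has squarefree discriminant of absolute value at most $C^n$. By Minkowski's bound, this is optimal apart from the value of $C$. A corollary is that for each $n \geq 3$, some quadratic field of discriminant at most $C^n$ in absolute value has an $A_n$-extension unramified at all finite primes. The classical examples have discriminants bounded by about $n^n$, and Bhargava's heuristic, read uniformly in $n$, would predict that nothing below $n^{n/2+o(n)}$ occurs.
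\end{abstract}

\section{Introduction and results}

Let $K$ be a number field of degree $n \geq 2$ and discriminant $\Delta(K)$. Its \emph{root discriminant} is $|\Delta(K)|^{1/n}$; by Minkowski's theorem, this exceeds a constant greater than $1$. If $\Delta(K)$ is squarefree, then the normal closure of $K$ has group $S_n$ and is unramified over $\QQ(\sqrt{\Delta(K)})$ at all finite primes \cite{kondo}.

Kedlaya \cite{kedlaya} constructed infinitely many fields of each degree and signature with squarefree discriminant. Bhargava, Shankar and Wang \cite{bsw} later proved that a positive proportion of the monic polynomials of each degree define such fields. These results concern a fixed $n$, and leave open the question of how soon the first squarefree discriminant appears. Bhargava's conjecture \cite{bhargava} predicts that the number of such fields with $|\Delta(K)| \leq X$ is asymptotic to
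\[
\frac{\#\{\sigma \in S_n : \sigma^2 = 1\}}{3\,\zeta(2)\,n!}\, X = n^{-n/2+o(n)} X.
\]
Taken at face value for large $n$, this suggests that the root discriminants of these fields grow at least like $n^{1/2+o(1)}$. We show that they need not grow at all.

\begin{theorem} \label{T:main}
There is an absolute constant $C$ such that for every integer $n \geq 2$, there exists a number field $K$ of degree $n$ for which $\Delta(K)$ is squarefree and $|\Delta(K)| \leq C^n$. Moreover, for some absolute $c>0$, we may take every prime factor of $\Delta(K)$ to exceed $cn^{1/8}$.
\end{theorem}

We obtain $K$ as the zero scheme of a random function $f$ of bounded height on a curve over $\ZZ$ whose genus is comparable to $n$. The discriminant is squarefree if modulo each prime, the zeros of $f$ are simple apart from at most one double zero (and none modulo $2$). Curves carrying enough functions of bounded height come from a Golod--Shafarevich tower over $\PP^1_\ZZ$ (\S 2 and \S 3). Two difficulties then remain.

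First, such a curve has on the order of $n$ points modulo each small prime, so a random $f$ has far too many double zeros. Our remedy is to replace a pair of curves $B, B'$ by the curve
\begin{equation} \label{eq:doubling}
\{(b,b') \in B \times B' : \tau(b)\tau'(b') = \ell\},
\end{equation}
where $\ell$ is a fixed prime and $\tau, \tau'$ are suitable functions (\S 4). We do this five times. The first step removes all points of low degree, which makes random functions equidistribute (\S 5). The next three thin out the points over small finite fields. The last confines the survivors to a subscheme on which $f$ can be prescribed at will (\S 7).

Second, the large primes cannot be treated by the usual geometric sieve of Ekedahl and Poonen \cite{ekedahl, poonen}, because no single parameter of $f$ runs over a long interval. We use an auxiliary polynomial instead (\S 6). The division into small, medium and large points follows \cite{poonen-bertini}.

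Theorem~\ref{T:main} and Minkowski's bound give the following.

\begin{cor} \label{C:least}
Let $s(n)$ be the least absolute value of a squarefree discriminant of a field of degree $n$. Then $\log s(n)$ lies between two positive constant multiples of $n$.
\end{cor}

Passing to normal closures, and using \cite{kedlaya} for the finitely many $n$ with $cn^{1/8} < \max S$, we also get a version of Kedlaya's application to quadratic fields which is uniform in $n$.

\begin{cor} \label{C:quadratic}
For each finite set $S$ of primes there is a constant $C_S$ with the following property. For every $n \geq 3$, some quadratic field unramified at $S$, with discriminant at most $C_S^n$ in absolute value, admits an $A_n$-extension unramified at all finite primes.
\end{cor}

The best earlier bound we know for all $n$ is $s(n) \leq n^n + (n-1)^{n-1}$, which comes from Osada's study \cite{osada} of $x^n-x-1$. Infinite families of bounded root discriminant go back to Golod and Shafarevich \cite{gs}; see \cite{odlyzko} for a survey. They come from class field towers, and so cannot have squarefree discriminants: if $F$ is a proper subfield of $K$, then $\Delta(F)^2$ divides $\Delta(K)$. The Golod--Shafarevich method was recently carried over to arithmetic surfaces by Chenal \cite{chenal} and by Keller and Pagano \cite{keller-pagano}. The tower in \S 2 is of the same kind as theirs; we include a proof because we need some particular properties of it.

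In what follows, $d$ is a sufficiently large power of $2$. Implied constants never depend on $d$ or on any random choice. They may depend on degrees $m$ and on numbers of factors $N$, all of which will be bounded absolutely. The letter $c$ denotes small positive constants of the same kind.

\section{Construction of a tower}

\begin{prop} \label{P:tower}
There exist a monic polynomial $\beta \in \ZZ[x]$ of some degree $2r \geq 8$ with distinct integer roots, and an even integer $Q_0$, with the following property. For every large power $d$ of $2$, there is a geometrically connected Galois cover $Y \to \PP^1_\QQ$, with group $G$ of order $d$, whose normalization $\pi: \cY \to \PP^1_\ZZ$ satisfies these conditions.
\begin{enumerate}
\item[(a)] The map $\pi$ is \'etale away from $\beta = 0$, and $D = \pi^{-1}(\infty)$ is a disjoint union of $d$ sections.
\item[(b)] The curve $Y$ is an unramified cover of the curve $z^2 = \beta(x)$.
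\item[(c)] The scheme $\cY$ is smooth over $\ZZ[1/Q_0]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $r$ be a large power of $2$, and let $\beta$ have roots $a_i = 2i$ and $a_i' = 2i+32r$ for $1 \leq i \leq r$. Let $Q_0$ be the product of the primes up to $34r$; their number $k$ is $o(r)$. Let $\Pi$ be the geometric pro-$2$ fundamental group of $\PP^1 \setminus \{\beta = 0\}$ based at $\infty$, modulo the squares of the inertia generators. Let $W$ be the free pro-$2$ product of $r$ groups of order $2$.

The $2$-adic discs $|x-a_i| \leq |2r|$ are disjoint and lie in $|x|<1$. The function $(x-a_i')/(x-a_i)$ is a square on $|x-a_i| > |8r|$. By Harbater's patching construction \cite[\S 8.4]{serre}, these double covers can be glued to realize any finite quotient of $W$ dominating the Frattini quotient. The resulting connected cover has inertia of order $2$ at each root of $\beta$, dominates $z^2 = \beta$ geometrically, and splits over the disc $|x| \geq 1$. Since $\Pi$ has only finitely many maps to each finite group, compactness gives a surjection $\Pi \to W$ all of whose large finite quotients have these properties.

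The Galois group of $\QQ$ acts on $\Pi$, and trivially on its Frattini quotient. The action therefore factors through a pro-$2$ group. It is unramified outside $Q_0$ by Grothendieck's specialization theorem \cite[XIII]{sga1}, so this group is generated by $k+1$ elements $\sigma$. Let $\Gamma$ be the quotient of $W$ by the images of the elements $\sigma(\gamma)\gamma^{-1}$, as $\gamma$ runs over $2r$ generators of $\Pi$. Then $\Gamma$ has generator rank $r$ and at most $r+2r(k+1) < r^2/4$ relations. By the Golod--Shafarevich inequality, it is infinite. Its finite quotients define covers over $\QQ$ of every large $2$-power degree, which satisfy (b) and in which $\infty$ splits completely.

Each of these covers splits over the disc $|x| \geq 1$ over $\QQ_2$, so $\pi$ is unramified along the fiber at $2$. For $p$ odd, Abhyankar's lemma shows that near the point $\infty$ modulo $p$, the cover is \'etale locally obtained by extracting a root of $p$. Since $\infty$ splits, it is unramified there. Purity now gives (a), and Abhyankar's lemma along $\beta = 0$ gives (c).
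\end{proof}

The fibers of $\cY$ are Cohen--Macaulay and generically smooth, hence reduced. The form $dx/z$ identifies the dualizing sheaf with $\cO((r-2)D)$, as one checks in codimension $1$. Let $A$ be the ring of functions on $\cY \setminus D$; it is stable under $z\,d/dx$.

For $N \geq 1$, put $A_N = A^{\otimes N}$. Write $x_i, z_i, D_i$ for the pullbacks of $x, z, D$ from the $i$-th factor of $\cY^N$, and put
\[
\cD = D_1 + \cdots + D_N, \qquad \Lambda_m = H^0(\cY, mD)^{\otimes N} \subset A_N, \qquad V_m = \Lambda_m \otimes \RR.
\]
For $m \geq r$, the Riemann--Roch theorem gives the following facts. The rank of $\Lambda_m$ is $\asymp d^N$. For $N=1$ we have $\Lambda_{m+1} = \Lambda_m + x\Lambda_m$, so $\Lambda_m$ generates the ring $A_N$ for every $N$. Finally, over a field in which $Q_0 \neq 0$, any product of subschemes of $\cY$ of length at most $d$ imposes independent conditions on $\Lambda_m$. In particular, so does any subscheme of $\cY^N$ of length at most $d$.

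\section{Controlling heights}

In this section, we show that a real function can be rounded to an integral one with an error which is bounded on average.

Give $Y(\CC)^N$ the pullback of the product of the Fubini--Study probability measures; it has total mass $d^N$. For $g \in V_m$, put
\[
|g|_m = |g| \prod_i (1+|x_i|^2)^{-m/2}, \qquad \|g\|^2 = \int |g|_m^2.
\]
The sum of $|g|^k$ over the fibers of $\pi^N$ is plurisubharmonic, so
\begin{equation} \label{eq:sup}
\sup |g|_m^k \ll_k \int |g|_m^k \qquad (k \geq 2).
\end{equation}
Hence multiplication $V_m \otimes V_{m'} \to V_{m+m'}$ has bounded norm. Also, a standard Gaussian vector $w \in V_m$ satisfies $\EE |w|_m^2 \ll 1$ at each point, and so $\EE \sup |w|_m \ll_\epsilon d^\epsilon$.

The norm to $\ZZ[x_1,\dots,x_N]$ of a nonzero $g \in \Lambda_m$ is a nonzero polynomial, so $\int \log |g| \geq 0$. By Jensen's inequality and Minkowski's theorem,
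\begin{equation} \label{eq:short}
\|g\| \gg d^{N/2} \quad (0 \neq g \in \Lambda_m), \qquad \covol(U) \geq c^{\rank U} \quad (U \subseteq \Lambda_m).
\end{equation}

Call a Euclidean lattice \emph{$t$-fine} if each of its quotient lattices, of rank $\rho$ say, has covolume at most $t^\rho$. The image of a $t$-fine lattice under a map of lattices of norm at most $t'$ is $tt'$-fine. A lattice spanned over $\QQ$ by $t$-fine sublattices is $t$-fine. We use the following theorem of Letwin, Reis and Rothvoss \cite[Theorem~1.2]{lrr}: \emph{in any norm, the covering radius of a $t$-fine lattice is at most $t\sqrt{2e/\pi}$ times the expected norm of a standard Gaussian vector.} (For our purposes, one could instead combine \cite{rsd} with \cite{klartag-lehec}.)

\begin{prop} \label{P:round}
For $m \geq (N+3)r$, the lattice $\Lambda_m$ is $O(1)$-fine. Consequently, $\Lambda_m$ and all of its quotient lattices have covering radius $O(d^{N/2})$, and $\Lambda_m$ is generated by elements $g$ with $\sup |g|_m \leq d^{1/100}$.
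\end{prop}

The proof needs two lemmas about a single factor.

\begin{lemma} \label{L:covolume}
For $N=1$ and $m \geq r$, we have $\covol(\Lambda_m) \leq \exp(O(d))$.
\end{lemma}
\begin{proof}
Let $Y'$ be the double cover of $Y$ given by $w^2 = x^{2k}+4$, where $k = m-r+2$. It has genus $O(d)$ and a rational point. Its normalization over $\PP^1_\ZZ$ is \'etale at the generic point of each fiber. Let $\mathcal{N}$ be the lattice of N\'eron differentials of its Jacobian, with the $L^2$ norm. By a theorem of Bost \cite[Appendice]{gaudron-remond}, the Faltings height of an abelian variety of dimension $g$ is at least $-g\log(2\pi^2)/2$. Hence $\covol(\mathcal{N}) \leq \exp(O(d))$.

Write $\eta \in \mathcal{N}$ as $(f_0+f_1w)\,dx/(zw)$. By the N\'eron mapping property, $\eta$ and its conjugate are regular at the generic points of all fibers. Thus $\eta \mapsto (2f_0,2f_1)$ embeds $\mathcal{N}$ with finite index in $\Lambda_m \oplus \Lambda_{r-2}$. This map has bounded norm, because the two summands of $\eta$ are orthogonal and $|z|^2 \ll (1+|x|^2)^r$, $|w|^2 \ll (1+|x|^2)^k$. We conclude by applying \eqref{eq:short} to $\Lambda_{r-2}$.
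\end{proof}

\begin{lemma} \label{L:span}
For $N=1$ and $m \geq 3r$, the space $V_m$ is spanned by elements $g \in \Lambda_m$ with $\sup |g|_m \ll 1$.
\end{lemma}
\begin{proof}
Let $a \geq r$. Cover $\PP^1(\CC)$ by finitely many fixed small discs. Their preimages have $O(d)$ components, each of degree at most $2$. On each component, a standard Gaussian vector in $V_a$ has supremum $O(1)$ with probability at least $1/2$. By the Gaussian correlation inequality \cite{royen}, symmetric convex events are positively correlated, so these bounds hold simultaneously with probability at least $2^{-O(d)}$. The set $\{\sup |g|_a \leq H\}$ therefore has volume at least $(cH)^{\dim V_a}$. By Lemma~\ref{L:covolume}, it contains at least $(cH)^{\dim V_a}$ lattice points (with a smaller $c$). Let $U_a$ be their span. By \eqref{eq:short}, they are $c$-separated in the supremum norm, so there are at most $O(H)^{\dim U_a}$ of them. For a large constant $H$, it follows that $U_a$ has codimension at most $d/20$. Note that $U_a$ is stable under $G$.

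It suffices to show that $U_r U_{m-r}$ spans $V_m$, and we may extend scalars to $\CC$. Let $\xi$ be a functional killing these products. The form $\xi(ss')$ on $V_r \times V_{m-r}$ has rank at most $d/10$, so its left kernel has a base divisor $E$ of degree at most $d/10$. By the base point free pencil trick, $\xi$ kills $H^0(mD-E)$.

For effective $E,E'$ of degree at most $d/2$, we have
\[
H^0(mD-E)+H^0(mD-E') = H^0(mD-\min(E,E')).
\]
So among such divisors there is a least one $E_\xi$ for which $\xi$ kills $H^0(mD-E_\xi)$, and $\deg E_\xi \leq d/10$. Choose $\xi$ so that the support of $E_\xi$ is as large as possible. For $\gamma \in G$, the support attached to a general combination of $\xi$ and $\gamma\xi$ is the union of the two supports. Hence the support of $E_\xi$ is stable under $G$. Since every orbit has at least $d/2$ points, $E_\xi = 0$. Thus no nonzero $\xi$ exists.
\end{proof}

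\begin{proof}[Proof of Proposition~\ref{P:round}]
For a large constant $t$, let $U \subseteq \Lambda_r$ be the largest sublattice minimizing $\covol(U)\,t^{-\rank U}$; it is a step of the canonical filtration \cite{grayson}. Then $U$ is $t$-fine and stable under $G^N$. Lemma~\ref{L:covolume} gives $\covol(\Lambda_r) \leq \exp(O(d^N))$. Comparing with \eqref{eq:short}, we see that $U$ has corank $O(d^N/\log t)$, which is less than $(d/2)^N$. An orbit of $G^N$ imposes at least $(d/2)^N$ conditions, so $U$ has no base point on $Y(\CC)^N$.

The Koszul complex of $N+1$ general elements of $U$ now shows that $U V_{m-r}$ spans $V_m$. By Lemma~\ref{L:span}, $V_m$ is spanned by sublattices $gU$ with $\sup |g|_{m-r} \ll 1$, and each of these is $O(1)$-fine. This proves the first assertion. The others follow from the theorem quoted above, since in any norm a lattice is generated by its vectors of length at most three times the covering radius.
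\end{proof}

We write $[w]$ for a lattice point nearest to $w$. Call an element of $A_N \otimes \RR$ \emph{controlled} if it is a sum of $O(1)$ products of $O(1)$ elements $g \in V_{O(1)}$ with $\|g\| \ll d^{N/2}$. For example, $w-[w]$ is controlled for $w \in V_m$ with $m$ as in Proposition~\ref{P:round}. This class is stable under sums, products and the adjunction of variables. By Cauchy's estimates on the curve $z^2=\beta$, it is also stable under the derivations $z_i\, \partial/\partial x_i$. From now on, put $m_1 = 35r$, so that Proposition~\ref{P:round} applies for $m \geq m_1$ and $N \leq 32$.

\begin{lemma} \label{L:leading}
For any subset of the $d$ sections in $D$, there is a controlled $\chi \in H^0(\cY, m_1D)$ such that $\chi/x^{m_1}$ equals $1$ on these sections and $0$ on the others.
\end{lemma}
\begin{proof}
Put $m = m_1$. A fixed cutoff function near $\infty$ gives a smooth section $\chi_0$ with these values which is holomorphic near $D$. Solve $\bar\partial w = \bar\partial\chi_0$ in $\cO((m-1)D) = \omega \otimes \pi^*\cO(m-r+1)$. As the metric and the cutoff come from $\PP^1$, H\"ormander's estimate gives $\|w\|^2 \ll d$. Averaging $\chi_0-w$ with its conjugate, we get a real solution of norm $O(\sqrt{d})$. An integral solution exists because $H^1(\cY,(m-1)D) = 0$. The two differ by an element of $V_{m-1}$, which we round.
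\end{proof}

The next lemma will provide the bound on the discriminant.

\begin{lemma} \label{L:bezout}
Let $g_0,\dots,g_N \in A_N$ be controlled, with each a nonzerodivisor modulo the preceding ones. Then the product of the primes modulo which they have a common zero is at most $\exp(O(d^N))$.
\end{lemma}
\begin{proof}
We use heights of cycles as in \cite[\S 3]{bgs}. View the $g_i$ as sections of $L = \cO(m\cD)$. Let $\bar{L}_0$ be $L$ with the metric $|\cdot|_m$, and let $\bar{L}$ be $L$ with the metric $|\cdot|_m e^{-\varphi}$, where $\varphi = \frac12 \log(1+\sum |g_i|_m^2)$. Both metrics are semipositive, and $\int \varphi \ll d^N$ by Jensen's inequality. We have
\[
h_{\bar{L}}(\cY^N) = h_{\bar{L}_0}(\cY^N) + \sum_{j=0}^N \int \varphi\, c_1(\bar{L})^j c_1(\bar{L}_0)^{N-j}.
\]
The first term is $O(d^N)$ by the projection formula. Integration by parts shows that the integrals decrease with $j$. Hence $h_{\bar{L}}(\cY^N) \ll d^N$.

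The monomials in the $x_i$ generate $L$ and have norm at most $1$, so effective cycles have nonnegative height. The $g_i$ also have norm at most $1$. Intersect successively with their divisors, each time discarding the components inside $\cD$. The height never increases. We end with an effective zero-cycle supported on all of the common zeros, and the claim follows.
\end{proof}

\section{Construction of curves by doubling}

Fix a prime $\ell \nmid Q_0$, and put $Q = \ell Q_0$. Let $\cB \subseteq \cY^N$ be a closed subscheme, flat over $\ZZ$, with affine part $B = \cB \setminus \cD$. We call $\cB$ \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(i)] The generic fiber is a smooth curve. Every fiber $\cB_p$ is reduced and Gorenstein, and is geometrically integral if $p \nmid Q$.
\item[(ii)] The $D_i$ cut out pairwise disjoint divisors, finite over $\ZZ$. The projections to $Y$ have degrees $\delta_i \asymp d^{N-1}$. The dualizing sheaf is $\cO(E)$ for some $E$ with $0 \leq E \leq O(1)\cD$.
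\item[(iii)] The scheme $B$ is defined by a regular sequence of controlled elements $F_1,\dots,F_{N-1}$ of $A_N$. For $m$ exceeding a constant, $\Lambda_m$ surjects onto $H^0(\cB,m\cD)$, and every element of $V_m$ vanishing on $B$ lies in $\sum F_j V_{m+O(1)}$.
\item[(iv)] Every integer has the form $\sum a_i\delta_i$ with $a_i \in \ZZ$ and $a_i-a_j = O(d)$ for all $i,j$.
\item[(v)] The scheme $B$ carries a derivation $\partial = \sum c_i z_i\,\partial/\partial x_i$ with controlled $c_i \in A_N$. It has no zero on $B(\CC)$, and on $\cB(\CC)$ the function $\partial x_i$ has a pole wherever $x_i$ does. For $p \nmid Q$, the fiber $B_p$ is smooth wherever $\partial \neq 0$.
\end{enumerate}
For instance, $\cY$ is admissible.

Call a function $f$ on $B$ \emph{monic} if it is a section of $\cO(E)$ which generates this sheaf along $\cD$, for some Cartier divisor $E$ with $\cD \leq E \leq O(1)\cD$. Then $f: \cB \to \PP^1_\ZZ$ is finite and flat of degree $\deg E$. We can find monic functions of any large degree with prescribed behavior on a rather large subscheme.

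\begin{prop} \label{P:monic}
Let $\cB$ be admissible. Let $v_1,\dots,v_k \in A_N$ be $O(1)$ controlled elements with no common zero on $\cB(\CC)$. There is a constant $C_1$ such that whenever $C_1d^N \leq e \ll d^N$, there exists a controlled $f \in A_N$ with the following properties.
\begin{enumerate}
\item[(a)] On $\cB$, it is monic of degree $e$, with polar divisor at least $m\cD$ for some $m \gg e/d^N$.
\item[(b)] For each prime $p$, it is congruent modulo $(p,v_1,\dots,v_k)$ to a function on $B_p$ whose zero scheme consists of one reduced closed point on each irreducible component.
\end{enumerate}
\end{prop}
\begin{proof}
Write $e = \sum a_i\delta_i$ as in (iv). If $a = (s+2m_1)d+j$ with $s \geq 0$ and $0 \leq j < d$, apply Lemma~\ref{L:leading} to a set of $j$ sections and put $\psi_a = x^s(x\chi^2+x^{2m_1})$. This is monic of degree $a$ on $\cY$. Let $f_0$ be the sum over $i$ of the pullback of $\psi_{a_i}$ from the $i$-th factor. By (ii), $f_0$ is monic of degree $e$. Its polar divisor $E$ satisfies $m\cD \leq E \leq (m+O(1))\cD$ with $m \gg e/d^N$.

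On the generic fiber, the $v_i$ generate $\cO(E')$ for some $E'$ with $0 \leq E' \leq O(1)\cD$. By the pencil trick and (iii), there is an identity
\begin{equation} \label{eq:unit}
1 = \sum v_iw_i + \sum F_jw_j' \qquad (w_i, w_j' \in V_{O(1)}).
\end{equation}
Put $m' = m-C_2$, where the constant $C_2$ is chosen so that $v_iV_{m'+O(1)} \subseteq V_{m-1}$ for this same $O(1)$. Note that $C_2$ does not depend on $e$.

Now fix $p$, and let $\mathfrak{c}$ be the conductor of $\cB_p$. Choose a generator $s_0$ of $\cO(E)$ modulo the ideal $\mathfrak{m} = \mathfrak{c}\cdot\cO(m'\cD-E)$ which agrees with $f_0$ at the points of $\cD$. Let $\Gamma$ be a component of the normalization of $\cB_p$, with constant field $\FF_q$ and genus $g$, and let $\delta$ be the degree of $\cD$ on $\Gamma$. By (ii), on $\Gamma$ we have $g+\deg\mathfrak{m} \ll \delta$, while $e_\Gamma = \deg E|_\Gamma$ is at least $m\delta$.

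The pair $(\cO(E),s_0)$ is a ray class on $\Gamma$ modulo $\mathfrak{m}$. The number $h$ of ray classes of each degree is at most $q^{3g+\deg\mathfrak{m}}$. By the Riemann hypothesis for curves \cite[Chapter~9]{rosen}, our class contains
\[
\frac{1}{e_\Gamma}\left(\frac{q^{e_\Gamma}}{h} + O\big((g+\deg\mathfrak{m})\,q^{e_\Gamma/2}\big)\right)
\]
closed points. This is positive if $C_1$ is large. So on each $\Gamma$ there is a section of $\cO(E)$, congruent to $s_0$ modulo $\mathfrak{m}$, whose divisor is a single closed point. Since $\mathfrak{m} \subseteq \mathfrak{c}$, these descend to a section $f_p$ on $\cB_p$, and $f_p-f_0 \in H^0(\cB_p,m'\cD)$.

Condition (b) is vacuous except for the finitely many $p$ modulo which the $v_i$ have a common zero on $B$. By (ii), (iii) and the Chinese remainder theorem, some $w \in \Lambda_{m'}$ reduces to $f_p-f_0$ for all of these $p$. Put
\[
f = f_0 + w - \sum v_i[ww_i] - \sum F_j[ww_j'].
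\]
This satisfies (a) and (b), and it is controlled by \eqref{eq:unit}.
\end{proof}

We next check that the operation \eqref{eq:doubling} can be iterated.

\begin{lemma} \label{L:doubling}
Let $\cB,\cB' \subseteq \cY^N$ be admissible with the same $\delta_i$. Let $\tau,\tau'$ be controlled monic functions on them, of degrees $e$ and $e+1$, whose zero schemes are reduced modulo each prime dividing $Q$. Then the equation $\tau\tau' = \ell$ defines an admissible $\cB'' \subseteq \cY^{2N}$.
\end{lemma}
\begin{proof}
Let $E,E'$ be the polar divisors. The scheme $\cB''$ is a Cartier divisor on $\cB\times\cB'$ in the class $E+E'$. It is finite and flat over the conic $tt' = \ell$ in $\PP^1\times\PP^1$. In particular, it is flat over $\ZZ$ with Gorenstein fibers.

For $p \nmid Q$, the geometric fiber is integral because field extensions of coprime degrees are linearly disjoint. For $p \mid Q$, both maps are \'etale over $0$, so the fiber is generically \'etale over the conic, and hence reduced. Taking $p=\ell$, we also see that no critical value of $\tau$ or $\tau'$ in characteristic $0$ lies in the open $\ell$-adic unit disc. Thus $t$ and $\ell/t$ are never both critical, and the generic fiber is smooth. This proves (i).

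Condition (ii) holds by adjunction, and because $(\infty,\infty)$ is not on the conic; the new degrees are $(e+1)\delta_i$ and $e\delta_i$. Condition (iii) follows from the restriction sequence for $\cB''$ and the K\"unneth formula, since $H^1(m\cD-E)$ and $H^1(m\cD-E')$ vanish on all fibers once $m$ exceeds a constant. For (iv), write a given integer as $(e+1)n_1+en_2$ with $n_1-n_2 = O(d^N)$, and apply (iv) to $n_1$ and $n_2$.

For (v), take $\partial'' = \tau\,(\partial'\tau')\,\partial-\tau'\,(\partial\tau)\,\partial'$. It has no zero on $B''(\CC)$ by the statement on critical values. Where it is nonzero, so are $\partial$, $\partial'$ and $d(\tau\tau')$. Finally, if $(b,b') \in \cB''(\CC)$ with $b \in \cD$, then $b'$ is a simple zero of $\tau'$, so $\tau\,\partial'\tau'$ has a pole. The case $b' \in \cD$ is symmetric.
\end{proof}

Apply Proposition~\ref{P:monic} twice to $\cY$, with $k=1$ and $v_1 = Q$, to obtain $\tau, \tau'$ as in Lemma~\ref{L:doubling}. Let $\cB_1 \subset \cY^2$ be the resulting curve, and let $F = \tau\tau'-\ell$ be its equation. The point of this choice is that $A/(\ell,\tau)$ and $A/(\ell,\tau')$ are fields of degree at least $d$ over $\FF_\ell$.

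\section{Random functions}

Let $2 \leq N \leq 32$, and view $F$ as a function of the first two factors. Let $\bar\Lambda_m \subset \bar{V}_m$ be the images of $\Lambda_m \subset V_m$ modulo $F$, with the quotient norm. In this section, we construct a controlled random function which is well distributed on $F=0$. This is possible because the dual of $\bar\Lambda_m$ has no short vectors.

\begin{lemma} \label{L:dual}
Let $m$ exceed a suitable constant, and let $\lambda$ be a nonzero rational functional on $\bar{V}_m$.
\begin{enumerate}
\item[(a)] The form $\lambda(hh')$ on $V_{m_1}\times V_{m-m_1}$ has rank at least $d$.
\item[(b)] If $\lambda$ is integral on $\Lambda_m \cap I$ for an ideal $I \subseteq A_N$ of index at most $2^d$, then $\|\lambda\| \gg \sqrt{d}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), scale $\lambda$ to be primitive and reduce it modulo $\ell$. Put $H = H^0(\cY_\ell,mD)$, and let $J,J' \subset H$ be the kernels of the maps to the fields $A/(\ell,\tau)$ and $A/(\ell,\tau')$. Then $\lambda$ kills $J\otimes J'\otimes H^{\otimes(N-2)}$. If $\lambda$ kills $J \otimes H^{\otimes(N-1)}$, fix all arguments except the first. Otherwise, fix all except the second, taking the first in $J$. Either way, we can obtain a nonzero functional $\mu$ on one of the two fields. We may take each fixed argument of the form $x^ih$, with $i \leq m_1$ and $h$ of pole order at most $m-m_1$, because such elements span both $H$ and $J$. The form $\mu(hh')$ on the field is nondegenerate. The functions of pole order $m-m_1$ surject onto the field, and those of pole order $m_1$ have image of dimension at least $d$. This proves (a).

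For (b), let $\rho \geq d$ be the rank. The form is nondegenerate on a pair of quotients of $\Lambda_{m_1}$ and $\Lambda_{m-m_1}$. It is integral on a sublattice of index at most $2^d$ in the first of these, so its determinant is at least $2^{-d}$ in absolute value. Both quotients have covolume at most $\exp(O(\rho))$ by Proposition~\ref{P:round}. Hence the product of the $\rho$ nonzero singular values is at least $c^\rho$, and the sum of their squares is $\gg \rho$. This sum is $O(\|\lambda\|^2)$, because multiplication has bounded norm.
\end{proof}

Fix $m$ so large that Lemma~\ref{L:dual} applies from $m-4m_1$ on. Let $w_0$ be uniform in the Voronoi cell of $\bar\Lambda_m$. Let $w_1$ be an independent standard Gaussian vector in $\bar{V}_m$, replaced by $0$ if its norm exceeds a large constant times $d^{N/2}$. Then $[w_0+w_1]$ has a real lift $w$ of norm $O(d^{N/2})$, and an integral lift $w+Fw'$ with $w' \in V_{O(1)}$. So it has the controlled integral lift $g = w+F(w'-[w'])$. We call $g$ a \emph{basic random function}.

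For a character $\chi$ of $\bar\Lambda_m$, let $\|\chi\|$ be the least norm of a functional $\lambda$ with $\chi = \exp(2\pi i\lambda)$. The function $w \mapsto \chi([w])$ has a Fourier expansion over these $\lambda$, with coefficients of square sum $1$. Convolving with the Gaussian and using Parseval's identity, we get
\begin{equation} \label{eq:fourier}
|\EE\,\chi(g)| \leq \exp(-\|\chi\|^2)+\exp(-d),
\end{equation}
where the last term accounts for the truncation. Put $q^* = \exp(d^{1/100})$.

\begin{lemma} \label{L:random}
Let $g$ be a basic random function, and let $2 \leq q \leq q^*$.
\begin{enumerate}
\item[(a)] Let $I \subset A_N$ be an ideal of index at most $\exp(\sqrt{d})$ containing $F$ and a prime $p \nmid Q$. Then $g$ takes each value modulo $I$ with probability at most $2/[A_N:I]$.
\item[(b)] Let $\fp$ be a prime ideal containing $F$ but not $Q$, of index at least $q$ (possibly infinite). Then $g$ takes each value modulo $\fp$ with probability at most $3/q$.
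\item[(c)] Let $\cB$ be admissible with $F=0$ on $B$. Let $k$ be an algebraically closed field in which $Q \neq 0$, and let $\cO$ be the ring of a subscheme of $B_k$ of length at most $4$. Suppose either that $k$ has characteristic $0$ or at least $q$, or that the subscheme is supported at one point lying over the generic point of a fiber $B_p$. Then the sum of four independent copies of $g$ lies on a given hypersurface of degree $R$ in $\cO$ with probability $O(R^{O(1)}q^{-c})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows by Fourier inversion from \eqref{eq:fourier} and Lemma~\ref{L:dual}(b), since $\Lambda_m$ surjects onto $A_N/I$.

For a subgroup $H \subseteq \bar\Lambda_{a}$, let $\alpha_{a}(H,\rho)$ be the Haar measure of the set of $\chi$ with $\|\chi\| \leq \rho$ in the character group of $\bar\Lambda_a/H$. By \eqref{eq:fourier}, $g$ lies in a given coset of $H \subseteq \bar\Lambda_m$ with probability at most $\alpha_m(H,d^{1/100})+2/q^*$. So (b) follows from the claim that
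\begin{equation} \label{eq:alpha}
\alpha_a(\fp,d^{1/10}) \leq 1/q \qquad (m-3m_1 \leq a \leq m),
\end{equation}
where we write $\fp$ for the corresponding subgroup. This subgroup has index at least $q$, because any $d$ geometric points impose independent conditions. Thus \eqref{eq:alpha} is clear unless some nonzero functional $\lambda$ of norm less than $2d^{1/10}$ is integral on $\fp$. In that case we may take $\lambda$ rational.

By Proposition~\ref{P:round}, there is a generating set $\cV \ni 1$ of $\Lambda_{m_1}$ whose elements have supremum norm at most $d^{1/100}$. By Lemma~\ref{L:dual}(a), we can find $t = \lceil d^{1/50}\rceil$ independent functionals $\lambda(v\,\cdot\,)$ on $\bar{V}_{a-m_1}$ with $v \in \cV$. They are integral on $\fp$ and have norm at most $d^{1/8}$. In their span, round the vertices of a cube of side $2td^{1/8}$ to the lattice which they generate. We get $2^t$ functionals whose mutual distances lie between $2d^{1/10}$ and $d^{1/4}$. By Lemma~\ref{L:dual}(b) with $I = A_N$, the corresponding characters have the same mutual distances. Hence $\alpha_{a-m_1}(\fp,d^{1/10}) \leq 2^{-t} \leq 1/q$. Restriction of characters to $\bar\Lambda_{a-m_1}$ preserves Haar measure and does not increase norms, so \eqref{eq:alpha} follows.

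For (c), first let $S \subset \cO$ be a proper algebraic subgroup defined by equations of degree at most $R<q$. Let $S_j$ be the intersection of the preimages $v^{-1}S$, over all products $v$ of $j$ elements of $\cV$. For some $j \leq 3$, the groups $S_j$ and $S_{j+1}$ have the same identity component $S^0$. The elements of $\cO$ which multiply $S^0$ into itself form a Zariski closed subring containing $\cV$, and hence the image of $A_N$. This subring also contains $k$. In the first case this is because $S$ is a linear subspace, and in the second because the subring contains infinitely many scalars of the form $h^{p^2}$. Thus $S^0$ is a proper ideal. It lies in a maximal ideal of $\cO$, which contracts to a prime $\fp$ as in (b).

We can choose four products $v_i$ as above such that $S' = \bigcap v_i^{-1}S$ has identity component $S^0$. By B\'ezout's theorem, $S'$ has at most $R^4$ components. Put $a = m-3m_1$ and $\alpha = \alpha_m(S,d^{1/100})$, again writing subgroups of $\cO$ for their preimages. If $\chi_1,\dots,\chi_4$ are independent uniform characters trivial on $S$, then $\prod\chi_i(v_i\,\cdot\,)$ is uniform among the characters of $\bar\Lambda_a$ trivial on $S'$. Hence $\alpha_a(S',4d^{1/25}) \geq \alpha^4$, and so $\alpha_a(S^0,4d^{1/25}) \geq \alpha^4R^{-4}$. Choosing the best coset of the characters trivial on $\fp$ and translating, we get $\alpha_a(\fp,8d^{1/25}) \geq \alpha^4R^{-4}$. By \eqref{eq:alpha}, it follows that $g$ lies in any coset of $S$ with probability $O(Rq^{-1/4})$.

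Finally, we show by induction on $j$ that a sum of $j+1$ copies of $g$ lies on a proper irreducible subvariety $X \subset \cO$ of dimension at most $j$ and degree at most $R$ with probability $O(R^{O(1)}q^{-c})$. The group $S$ of translations preserving $X$ is defined by equations of degree at most $R$. Let $\sigma$ be a sum of $j$ copies, and let $g,g'$ be two more. By the Cauchy--Schwarz inequality,
\[
\Pr(\sigma+g \in X)^2 \leq \Pr\big(\sigma \in (X-g)\cap(X-g')\big).
\]
Unless $g-g' \in S$, the intersection has dimension less than $j$ and degree at most $R^2$. This completes the induction, and the case $j=3$ gives (c).
\end{proof}

\section{Controlling large primes}

Put $p^* = \exp((\log d)^2)$, and write $q(P)$ for the size of the residue field of a closed point $P$. The following is our substitute for the geometric sieve.

\begin{prop} \label{P:sieve}
Let $\cB \subset \cY^{32}$ be admissible with $F=0$ on $B$. Let $a,v \in A_{32}$ be controlled, and suppose that $v$ vanishes at each point of $B$ where $Q$ or $\partial$ does. Put $f = a+vg$, where $g$ is a sum of $16$ independent basic random functions. Then with probability $1-o(1)$ as $d \to \infty$, the following hold on the open set $v \neq 0$ of $B$.
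\begin{enumerate}
\item[(a)] For all $p>p^*$, the function $f$ has neither a triple zero nor two double zeros over $\overline{\FF}_p$.
\item[(b)] For all $p \leq p^*$, it has no double zero at a closed point $P \in B_p$ with $q(P)>q^*$.
\end{enumerate}
\end{prop}

Here and below, a double or triple zero means a zero of at least that order.

We need some elimination theory in a bounded number $N$ of variables. Say that $h \in A_N$ has \emph{size} at most $T$ if $|h| \leq \prod(2+|x_i|)^T$ at all complex points. For a prime ideal $\fp$ of $A_N$, consider the closure in $\PP^N_\ZZ$ of the image of $V(\fp)$ under $(x_1,\dots,x_N)$. The \emph{complexity} of $\fp$ is the sum of the degree and the height of this closure. (In characteristic $p$, the height is the degree times $\log p$.)

\begin{lemma} \label{L:elimination}
Let $L \geq T \geq d$, and let $\fp$ have complexity at most $T$, with $\dim A_N/\fp = \delta \geq 1$.
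\begin{enumerate}
\item[(a)] If $h \notin \fp$ has size at most $L$, then the minimal primes over $(\fp,h)$ have dimension $\delta-1$ and total complexity at most $L^{O(1)}$.
\item[(b)] The number of residues modulo $\fp$ of elements of size at most $L$ lies between $\exp(cL^\delta)$ and $\exp(T^{O(1)}L^\delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $h$ has size at most $L$, then its characteristic polynomial over $\ZZ[x_1,\dots,x_N]$ has degree $d^N$ and coefficients of size $O(d^NL)$. For (a), the lowest coefficient not in $\fp$ lies in $(\fp,h)$. Apply the arithmetic B\'ezout inequality \cite{bgs, kps} to this coefficient and the image of $V(\fp)$. At most $d^N$ primes lie over each component of the intersection.

For (b), choose a transcendence basis from among the $x_i$. Polynomials in these variables give the lower bound. Each other $x_i$ satisfies an equation of size $T^{O(1)}$ over them modulo $\fp$, by the standard bounds for projections \cite{kps}. Multiply a polynomial of size $L$ by a fixed power of the leading coefficients, and divide by these equations. The remainder has size $T^{O(1)}L$ and degree $T^{O(1)}$ in the other variables. Counting remainders gives the upper bound for polynomials. In general, the characteristic polynomial of $h$ modulo $\fp$ determines $h$ modulo $\fp$ up to $d^N$ choices.
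\end{proof}

\begin{lemma} \label{L:sieve}
Let $X$ be a closed subscheme of $\operatorname{Spec} A_N$, and let $\Omega \subseteq X$ be stable under generization. Let $\theta$ be a random vector in $A_N^s$, with $s \leq 4$, whose entries have size at most $d$. Suppose that for some $\epsilon \in (0,1)$:
\begin{enumerate}
\item[(a)] at each closed point of $\Omega$, $\theta$ takes any given value with probability at most $\epsilon$;
\item[(b)] at each other point of $\Omega$, $\theta$ lies on any given hypersurface of degree at most $1/\epsilon$ with probability at most $\epsilon$.
\end{enumerate}
Let $T \geq d$. Let $\fp \in X$ have dimension $\delta<s$ and complexity at most $T$, and let $a \in A_N^s$ have size at most $T$. If $\theta_0,\dots,\theta_\delta$ are independent copies of $\theta$, then $a+\theta_0+\cdots+\theta_\delta$ vanishes at some closed point of $\Omega\cap V(\fp)$ with probability at most $T^{O(1)}\epsilon^{c}$.
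\end{lemma}
\begin{proof}
We may assume that $\fp \in \Omega$. We induct on $\delta$, the case $\delta=0$ being (a). Put $L = \lfloor\epsilon^{-c'}\rfloor$ for a small constant $c'$. We may assume that $L$ exceeds a large fixed power of $T$, as otherwise the bound is trivial. Put $M = \lfloor L^s/T^{C_3}\rfloor$ for a large constant $C_3$, and let $\sigma_1,\dots,\sigma_M$ be independent copies of $\theta_1+\cdots+\theta_\delta$.

Consider polynomials in $s$ variables, of degree less than $L$ in each, whose coefficients have size at most $L$. By Lemma~\ref{L:elimination}(b), at least $\exp(cL^{\delta+s})$ of them are distinct modulo $\fp$. Their values at $\sigma_i$ have size $O(LT)$, and so lie in at most $\exp(T^{O(1)}L^\delta)$ residue classes. By the pigeonhole principle, some difference $P$ of two of them is nonzero modulo $\fp$, but vanishes modulo $\fp$ at every $\sigma_i$.

Put $h = P(-a-\theta_0)$, which has size $O(LT)$. Since $\theta_0$ is independent of $P$, hypothesis (b) shows that $h \in \fp$ with probability at most $\epsilon$. By construction, for every $i$, each zero of $a+\theta_0+\sigma_i$ on $V(\fp)$ is a zero of $h$.

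Now condition on $\theta_0$, and fix any $h' \notin \fp$ of size $O(LT)$. By Lemma~\ref{L:elimination}(a) and induction, $a+\theta_0+\sigma_i$ vanishes at a closed point of $\Omega\cap V(\fp,h')$ with probability at most $L^{O(1)}\epsilon^c$. For small $c'$, this is at most $1/(3M)$. These events are independent as $i$ varies, so the probability that $M'$ of them occur is at most $3^{-M'}$. Take $M' = \lceil T^{C_4}L^\delta\rceil$ for a large constant $C_4$, and sum over the residue classes of $h'$. Except with probability $1/L$, fewer than $M'$ of the events occur for every $h'$, and in particular for $h$ when $h \notin \fp$.

Taking the expected number of $i$ for which $a+\theta_0+\sigma_i$ has a zero, we see that the probability in the statement is at most $M'/M+\epsilon+1/L$. Since $\delta<s$, this is at most $T^{O(1)}/L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:sieve}]
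Let $h$ be $v$ times a sum of four basic random functions. We apply Lemma~\ref{L:sieve} in three ways. In each case $X$ is integral, of dimension $s-1$, and has complexity $d^{O(1)}$ by Lemma~\ref{L:elimination}(a). Any unused copies of $h$ are absorbed into $a$.

For triple zeros, take $X = B$ and $\theta = (h,\partial h,\partial^2h)$. For two double zeros, take $X = B\times B$, and let $\theta$ consist of $(h,\partial h)$ on each factor. In both cases, let $\Omega$ be the set of points of characteristic $0$ or greater than $p^*$ at which $v \neq 0$ (on both factors, and off the diagonal, in the second case). At such a point, $\theta$ is a system of linear coordinates on the ring $\cO$ of a triple point or of two double points. So Lemma~\ref{L:random} gives the hypotheses with $\epsilon = (p^*)^{-c}$. The probability of failure is $d^{O(1)}(p^*)^{-c} = o(1)$.

For (b), take $X = B_p$ and $\theta = (h,\partial h)$. Let $\Omega$ be the set of points at which $v \neq 0$ and the residue field has more than $q^*$ elements. Now we may take $\epsilon = (q^*)^{-c}$. The sum over $p \leq p^*$ of the probabilities of failure is at most $p^*d^{O(1)}(q^*)^{-c} = o(1)$.
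\end{proof}

\section{Controlling small primes}

Proposition~\ref{P:sieve} says nothing about small points, and $\cB_1$ may have too many of them for a union bound. We now produce a curve on which they can be set aside.

\begin{prop} \label{P:small}
There exist an admissible $\cB \subset \cY^{32}$ with $F=0$ on $B$, and controlled $u,u' \in A_{32}$ with no common zero on $\cB(\CC)$, such that the following holds. Let $U$ be the complement of $V(u,u')$ in $B[1/Q]$. Then $U(\FF_p)$ is empty for $p \leq d^4$, and
\begin{equation} \label{eq:risk}
\sum_{\substack{P \in U \\ \deg P \geq 2}} \frac{1}{q(P)^2} + \sum_p \left(\frac{\#U(\FF_p)}{p^3}+\frac{\#U(\FF_p)^2}{p^4}\right) = o(1).
\end{equation}
\end{prop}
\begin{proof}
We define random admissible curves $\cB_j \subset \cY^{2^j}$ for $j \leq 5$, starting from $\cB_1$. Take two independent copies $\cB_j,\cB_j'$. Apply Proposition~\ref{P:monic} to them with $v_1=Q$, to get functions $\tau_0,\tau_0'$ of degrees $e$ and $e+1$, where $e$ is a fixed large multiple of $d^{2^j}$. Put $\tau = \tau_0+Qg$ and $\tau' = \tau_0'+Qg'$, with new independent basic random functions $g,g'$. These are still monic. Define $\cB_{j+1}$ by Lemma~\ref{L:doubling}. We will take $\cB = \cB_5$.

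Let $p \nmid Q$. A point $b \in B_j(\overline{\FF}_p)$ is a tuple of $2^{j-1}$ points of $B_1$. Its \emph{type} is the list $(q_i)$ of the sizes of their residue fields, which determines $q(b)$. Put $q_-(b) = \min q_i$. We claim that the expected number of points of a given type with $q(b) \leq d^{100}$ is
\begin{equation} \label{eq:count}
\ll q_-(b) \prod_i \big(1+d^2/\sqrt{q_i}\big).
\end{equation}
For $j=1$ this is the Weil bound, which holds for geometrically integral curves in terms of the arithmetic genus \cite{aubry-perret}. By Lemma~\ref{L:random}(a), a given pair $(b,b')$ lies on $B_{j+1}$ with probability at most $2/\max(q(b),q(b'))$. So \eqref{eq:count} follows by induction.

Call a point $b$ of $B_4$ \emph{small} if $p \leq d^4$, $q_-(b) \leq d^{11}$ and $q(b) \leq d^{100}$. Let $I$ be the ideal of the small points. By \eqref{eq:count},
\[
\EE \log[A_{16}:I] \ll \sum_{p \leq d^4} \log p \sum_{q = p^i \leq d^{11}} q\big(\log d+d^2/\sqrt{q}\big)^8 \ll d^{16}.
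\]
So with probability at least $9/10$, the index is at most $\exp(O(d^{16}))$. The image of $\Lambda_m$ in $\cO(B_4)$ has rank $\gg md^{16}$, and each of its classes modulo $2$ has a controlled representative by Proposition~\ref{P:round}. For a large constant $m$, two of these representatives are congruent modulo $I$. Their difference $u$ is controlled, is nonzero on $B_4$, and vanishes at all small points. Define $u'$ on $B_4'$ in the same way.

Each of $u,u'$ has $O(d^{16})$ complex zeros, and both are chosen before the last pair $\tau,\tau'$. By Lemma~\ref{L:random}(b), with probability $1-o(1)$ we have $\tau(b) \neq 0$, $\tau'(b') \neq 0$ and $\tau(b)\tau'(b') \neq \ell$ for all affine zeros $b$ of $u$ and $b'$ of $u'$. Then $u$ and $u'$ have no common zero on $\cB_5(\CC)$. For $p \leq d^4$, all $\FF_p$-points of $B_4$ and $B_4'$ are small, so $U(\FF_p)$ is empty.

It remains to show that the sum \eqref{eq:risk}, taken over the points $P = (b,b')$ for which $b$ and $b'$ are not both small, has expectation $o(1)$. The curve $\cB_5$ has arithmetic genus $O(d^{32})$. So by the Weil bound, the points with $q(P)>d^{100}$ contribute $o(1)$. For each $p$, the other points fall into $O((\log d)^{16})$ types.

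Suppose first that $p \leq d^4$. Then one of $b,b'$ has all $q_i>d^{11}$. By \eqref{eq:count}, the expected number of points of each type is $O(q_-(P)+d^{16})$, and $q(P) \geq \max(q_-(P),d^{11})$. So each type contributes $O(d^{-6})$, and the total is $o(1)$.

Suppose next that $d^4<p \leq d^{100}$. The expected number of points of each type is now $O(q_-(P))$. Thus the points of degree at least $2$ contribute $O((\log d)^{16}p^{-2})$. For $\nu_j = \#B_j(\FF_p)$, we have $\nu_1 \ll p$ and $\EE\nu_j \ll p$. Lemma~\ref{L:random}(a), applied to pairs of points, gives
\[
\EE\nu_{j+1}^2 \leq \EE\nu_{j+1}+2p^{-2}(\EE\nu_j^2)^2.
\]
Hence $\EE\nu_5^2 \ll p^2$, and the rational points contribute $O(p^{-2})$. Summing over $p>d^4$ gives $o(1)$. By Markov's inequality, all of the required properties hold together with positive probability.
\end{proof}

We can now assemble the field.

\begin{proof}[Proof of Theorem~\ref{T:main}]
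By \cite{kedlaya}, we may assume that $n$ is large. For each $d$, take $\cB,u,u'$ as in Proposition~\ref{P:small}, and fix a prime $p_0 \nmid Q$. Let $v_1,\dots,v_k$ be the elements
\[
(Qp_0\,u\,s)^2, \quad (Qp_0\,u'\,s)^2 \qquad (s \in \{\partial x_j, \partial z_j : 1 \leq j \leq 32\}).
\]
By (v) and Proposition~\ref{P:tower}(b), the functions $s$ have no common zero on $\cB(\CC)$, so neither do the $v_i$. Let $Z$ be the zero locus of the $v_i$ in $B$. Its complement lies in $U$, and is smooth over $\ZZ$ with $\partial \neq 0$.

Let $C_1$ be the constant of Proposition~\ref{P:monic} for these $v_i$; it does not depend on $d$. Choose $d$ with $C_1d^{32} \leq n < C_1(2d)^{32}$, and let $f_0$ be the resulting monic function of degree $n$. Put
\[
f = f_0+\sum_v v\,g_v,
\]
where $v$ runs over the elements $v_i$ and $v_i+v_j$, and the $g_v$ are independent sums of $16$ basic random functions. Then $f$ is controlled. It is monic of degree $n$, provided that $C_1$ was taken large enough. So $R = \cO(B)/(f)$ is a free $\ZZ$-module of rank $n$. Since $B_{p_0}$ is irreducible and $p_0$ divides every $v_i$, the ring $R/p_0R$ is a field. Hence $K = R\otimes\QQ$ is a field of degree $n$.

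At a closed point $P \in Z$, every $v_i$ lies in the square of the maximal ideal. By Proposition~\ref{P:monic}(b), the zero scheme of $f$ in the fiber through $P$ is therefore reduced (or empty) at $P$.

Given one or two points outside $Z$, some $v$ is nonzero at each of them. Fix this $v$, and condition on all of the other summands of $f$. By Lemma~\ref{L:random}(a) and \eqref{eq:risk}, the probability is $o(1)$ that for some $p \leq p^*$, the function $f$ has on $v \neq 0$ a double zero $P$ of degree at least $2$ with $q(P) \leq q^*$, a rational triple zero, or two rational double zeros. Proposition~\ref{P:sieve} covers all remaining points and primes.

We may thus fix $f$ so that for every prime $p$, the scheme $\operatorname{Spec}(R\otimes\overline{\FF}_p)$ is reduced except for at most one point of length $2$, and is reduced if $p \leq d^4$. So $K$ is unramified at every $p \leq d^4$. At any other prime, inertia acts on the embeddings of $K$ trivially or through a single transposition, and hence tamely. This shows that $\Delta(K)$ is squarefree, with all prime factors greater than $d^4 \gg n^{1/8}$.

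Finally, modulo each prime dividing $\Delta(K)$, the controlled elements $F_1,\dots,F_{31},f,\partial f$ have a common zero. The element $\partial f$ is nonzero in $K$, because the complex zeros of $f$ are simple. Lemma~\ref{L:bezout} gives $|\Delta(K)| \leq \exp(O(d^{32})) \leq C^n$.
\end{proof}

\section{Further remarks}

The constant $C$ produced by the proof is enormous, and we have made no effort to estimate it. It would be interesting to know whether $s(n)^{1/n}$ converges, and how its values compare with the root discriminants of class field towers.

Theorem~\ref{T:main} does not conflict with Bhargava's conjecture, which concerns the limit $X \to \infty$ with $n$ fixed. It does show that the conjectured main term cannot be used to locate the first field of large degree: at $X = C^n$, that term is $n^{-n/2+o(n)}$.

Two features of Kedlaya's construction are missing from ours. First, we do not prescribe the signature, so Corollary~\ref{C:quadratic} says nothing about the infinite places. The obstacle is that Proposition~\ref{P:round} bounds the rounding error by a constant only in mean square, whereas counting real zeros calls for such a bound at every point. Second, we have no reason to expect our rings of integers to be monogenic. The method depends on using curves of large genus in place of $\PP^1$, and it does not decide whether there are irreducible integer polynomials of large degree $n$ with discriminant at most $C^n$.

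\end{document}
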